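# Polymer ground states in every dimension: power-law fluctuations, coalescence, and one force–one solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness and coalescence of one-sided minimizers with a given slope for the Burgers equation with Poisson kicks on $\mathbb R^d$, for every $d$. The one force–one solution principle follows. The main tool is an entropy theorem for optimal paths in graphs of polynomial size. It also shows that ground-state energies of directed polymers, and first-passage times on $\mathbb Z^d$, fluctuate by a positive power of the distance in every dimension. As a further consequence, we solve the Benjamini–Kalai–Schramm midpoint problem in all dimensions, for weights with a bounded density and an exponential moment.

## 1. Results

### 1.1 One-sided minimizers

Bakhtin and Chen [BC] study paths in $\mathbb R^d$ with energy $\sum_k\big(\frac12|\gamma_k-\gamma_{k-1}|^2+F_k(\gamma_k)\big)$. The open problem motivating their work is uniqueness, for $d\ge2$, of infinite-volume Gibbs measures and of one-sided minimizers with a given slope. We solve the problem for minimizers when the potential is Poissonian.

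Let $\Pi_k$, $k\in\mathbb Z$, be independent unit-intensity Poisson processes on $\mathbb R^d$. Give the points i.i.d. marks in $(0,1]$ with a bounded density. Let $\xi_k(x)$ be the mark of $x$ if $x\in\Pi_k$, and $0$ otherwise. We take $F_k=-\xi_k$ and work with minus the energy, the *reward*
$$\mathcal R(\gamma)=\sum_{k=i+1}^j\Big(\xi_k(\gamma_k)-\tfrac12|\gamma_k-\gamma_{k-1}|^2\Big),\qquad T_{i,j}(x,y)=\max_{\gamma_i=x,\ \gamma_j=y}\mathcal R(\gamma).$$
A path is a *minimizer* if it has least energy between every two of its points. A one-sided minimizer $(\gamma_k)_{k\ge i}$ has *slope* $v$ if $\gamma_k/k\to v$.

A *global solution* is a sequence of continuous functions satisfying
$$h_i(x)=\max_y\,[T_{i,j}(x,y)+h_j(y)],\qquad i<j. \tag{1}$$
This is the Hopf–Lax formula for the kicked inviscid Burgers equation, with time $-i$ and velocity $-\nabla h_i$.

**Theorem 1.** Fix $d\ge1$ and $v\in\mathbb R^d$. Almost surely:

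(a) A one-sided minimizer of slope $v$ starts from every point of $\mathbb Z\times\mathbb R^d$. Any two such minimizers coincide from some time on.

(b) There is a global solution with $h_i(x)=v\cdot x+O(1+|x|^{6/7})$ for each $i$.

(c) Let $\varphi_N$ be any continuous functions with $\sup_y|\varphi_N(y)-v\cdot y|/(N+|y|)\to0$ along a sequence $N\to\infty$. Put $h_i^N(x)=\max_y[T_{i,N}(x,y)+\varphi_N(y)]$. Then, along that sequence, $h_i^N-h_i^N(0)\to h_i-h_i(0)$ locally uniformly.

Moreover, the minimizer of slope $v$ from a deterministic point is a.s. unique. The sequence $h_i-h_i(0)$ is stationary in $i$. Up to an additive constant, $h$ is the only global solution with this stationarity and with $h_i(x)=v\cdot x+o(|x|)$.

### 1.2 Fluctuations

Let $T$ be the optimal value in one of the following models.

- **(P)** The model above, with $T=T_{0,n}(0,0)$ and $d\ge1$.
- **(L)** The zero-temperature lattice polymer. Here $T$ is the maximum of $\sum_{k=1}^n\xi(k,\gamma_k)$ over nearest-neighbour walks in $\mathbb Z^d$, $d\geq1$, started at $0$. The endpoint is free or fixed. The weights are i.i.d. with a bounded density.
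- **(F)** First-passage percolation on $\mathbb Z^d$, $d\ge2$, with $T=T(0,x)$ and $n=|x|$. The edge weights are i.i.d. and nonnegative, with a bounded density and a finite exponential moment.

**Theorem 2.** In each model, for every $\delta>0$ there is $c>0$ such that, for all large $n$,
$$\sup_{t\in\mathbb R}\mathbb P(|T-t|\le n^c)\le\delta .$$
In particular $\operatorname{Var}T\ge n^{c'}$ for some $c'>0$ and all large $n$.

Thus the fluctuation exponent is positive in every dimension. In this sense these models have no upper critical dimension.

**Theorem 3.** In model (F), let $\mu$ be the time-constant norm and $\gamma(x,y)$ the geodesic. Put $\mathcal M_x=\{y:\frac13\mu(x)\le\mu(y)\le\frac23\mu(x)\}$. As $|x|\to\infty$:

(a) For each fixed $u\in\mathbb Z^d$, the geodesics $\gamma(0,x)$ and $\gamma(u,x+u)$ coincide in $\mathcal M_x$ with probability tending to one.

(b) $\max_{y\in\mathcal M_x}\mathbb P(y\in\gamma(0,x))\to0$.

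### 1.3 Previous results

One force–one solution is known on tori [EKMS, IK] and on the line [BCK, B, BL]. Bakhtin and Khanin [BKh] describe the conjectural general picture. For Gaussian forcing, Li [L] recently proved existence in all dimensions and uniqueness for $d=1$. For homogeneous forcing in higher dimensions, uniqueness results have concerned weak disorder at positive temperature; see [HKN]. The proofs on the line use the ordering of paths.

For first-passage percolation in the plane, Newman and Piza [NP] proved $\operatorname{Var}T\ge c\log n$, and a power lower bound in directions of curvature. See [BSS, AB] for fluctuation bounds in rotationally invariant models. To my knowledge, on $\mathbb Z^d$ with $d\ge3$ the best unconditional lower bound was Kesten's constant [K], and divergence of the variance was open (see [ADH]).

The midpoint problem [BKS] was solved in the plane by Damron and Hanson [DH], assuming differentiability of the limit shape, and unconditionally by Ahlberg and Hoffman [AH]. Dembin, Elboim and Peled [DEP1] gave a quantitative planar version. For $d\ge3$, Alexander [A2] solved it under unproved hypotheses, and [DEP2] bounded the number of exceptional edges.

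Theorems 1–3 need neither planarity nor unproved hypotheses. We do not treat positive temperature or the smooth potentials of [BC], and our exponents are far from sharp.

### 1.4 Method

Reveal the optimal path and all weights, except the weights on the path inside a window. We track the conditional entropy of $T$ as the window triples. If this entropy barely grows, the path weights in the two outer thirds must be strongly dependent (Lemma 5). Such dependence requires much information about the location of the path (Lemma 6). In a graph of polynomial size, only $O(\log n)$ information is available over order $\log n$ scales. So the entropy grows by a constant per scale.

For Theorem 1, power-law growth provides infinitely many scales at which fluctuations behave regularly. At each of them, with probability bounded below, an unusually good path forces all minimizers to meet. This part adapts known devices: skeleton sums [A1], record scales [BSS], straightness [N], and the use of the van den Berg–Kesten inequality against disjoint geodesics [BHS].

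We write $H$ for entropy, $\mathsf h$ for differential entropy and $I$ for mutual information. Constants $c,C$ may change from line to line.

## 2. An entropy theorem for optimal paths

Consider a finite directed graph with a source $o$ and a sink $z$ reachable from $o$. Paths are self-avoiding. Edges have deterministic costs. Some vertices are *marked*, and carry i.i.d. costs $\omega_v$ with distribution function $F$. The cost of a path is the sum over its edges and marked vertices.

Assume that the graph is acyclic or that all costs are nonnegative. Assume also that, a.s., distinct paths with the same endpoints have distinct costs. Let $X$ be the cheapest path from $o$ to $z$, and $T$ its cost. Each subpath of $X$ is cheapest between its endpoints.

Each vertex has a deterministic *level* $r(v)\in\mathbb R$, with $r(o)\le0$. For $W\subset\mathbb R$, let $X_W$ be the set of marked vertices of $X$ with level in $W$, and put
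$$\mathcal G_W=\sigma\big(X,(\omega_v)_{v\notin X_W}\big).$$

**Theorem 4.** Given $D\ge1$ and $\delta\in(0,1)$, there are $c,n_0>0$ with the following property. Let $n\ge n_0$ and $\ell_0=3n^{4/5}$. Suppose that:

1. There are at most $n^D$ vertices, and $F$ has density at most $D$.
2. The event $\mathcal B$ that $X$ visits some $u$ before some $v$ with $r(v)\le r(u)-n^{4/5}$ has probability at most $n^{-D}$.
3. With probability at least $1-\delta$, for every $W=(a,a+\ell_0]\subset[0,n]$, the set $X_W$ is nonempty and at least $|X_W|/D$ of its vertices satisfy $F(\omega_v)\ge1/D$.

Then $\mathbb P(|T-Y|\le n^c)\le3\delta$ for every $\mathcal G_{[0,n]}$-measurable $Y$.

### 2.1 A sum depends on its summands

**Lemma 5.** There is an absolute $c_0>0$ such that, for real random variables $A,B$ with a joint density,
$$I(A+B;A)+I(A+B;B)\ge c_0e^{-8I(A;B)}.$$

*Proof.* We use Kendall's notion of concordance. Let $\Delta A,\Delta B$ be the differences between two independent samples of $(A,B)$, and let $p=\mathbb P(\Delta A\,\Delta B>0)$. Then
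$$2p=\mathbb E[\operatorname{sgn}(\Delta A+\Delta B)\operatorname{sgn}\Delta A]+\mathbb E[\operatorname{sgn}(\Delta A+\Delta B)\operatorname{sgn}\Delta B].$$
The first expectation vanishes if the law of $(A+B,A)$ is replaced by the product of its marginals. By Pinsker's inequality it is at most $2\sqrt{I(A+B;A)}$. The second is bounded in the same way. Hence
$$I(A+B;A)+I(A+B;B)\ge p^2/2.$$

Suppose $I=I(A;B)<\infty$, and take $m=\lceil e^{2I+2}\rceil$ independent samples. Let $E$ be the event that the $A$-values and the $B$-values are in opposite orders. Under the product of the marginals, $E$ has probability $1/m!$. Data processing gives
$$mI\ge\mathbb P(E)\log m!-\log2 .$$
Since $\log m!\ge m(2I+1)$, we get $\mathbb P(E)\le1/2$. A union bound over pairs gives $\binom m2p\ge1/2$. So $p\ge m^{-2}$. ∎

### 2.2 Dependence requires information

Let $\mathcal F_b=\sigma(\omega_v:r(v)\le b)$. For $a\ge0$, let $\pi_a$ be the longest initial segment of $X$ all of whose levels are at most $a$. For $a\le b$, put
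$$e(a,b)=H(\pi_a\mid\mathcal F_b).$$
The segment $\pi_a$ is the cheapest path to its endpoint within levels $\le b$. Given $\mathcal F_b$, it therefore has at most $n^D$ possible values, and
$$0\le e(a,b)\le D\log n. \tag{2}$$

Fix $a\ge\ell\ge\ell_0$. Put $b=a+2\ell$ and $\pi=\pi_{a+5\ell/3}$. Let $S$ be the set of marked vertices of $\pi$ with level in $(a,a+\ell]$. Define
$$U=(\omega_v)_{v\in S},\qquad \Omega=(\omega_v)_{r(v)>b},\qquad \mathcal H=\sigma\big(\pi,(\omega_v)_{r(v)\le b,\ v\notin S}\big).$$

**Lemma 6.** We have $I(U;\Omega\mid\mathcal H)\le J(a,\ell)$, where
$$J(a,\ell)=e(a+\tfrac53\ell,b)+e(a-\ell,a)-2e(a-\ell,b)+\log9 .$$

*Proof.* Consider three conditional probabilities of realized values:

- $M$, that of $\pi$ given $\mathcal F_b$;
- $M_1$, that of $\pi_{a-\ell}$ given $\mathcal F_b$;
- $M_0$, that of $\pi_{a-\ell}$ given $\mathcal F_a$.

Then $M\le M_1$, and $M_0$ is $\mathcal H$-measurable. Put $\beta=\mathbb P(\mathcal B\mid\mathcal F_b)$, and let $\mathbb Q$ be the unconditional law of $\Omega$. Since $\sigma(\mathcal H,U)=\sigma(\mathcal F_b,\pi)$, the law of $\Omega$ given $(\mathcal H,U)$ is $\mathbb Q$ conditioned on an event of probability $M$.

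Condition on $\mathcal H$, and suppose $S\neq\emptyset$. Let $\omega'$ be any assignment of the costs above level $b$. Let $C_1(\omega')$ be the least cost of an $o$–$z$ path beginning with $\pi$, not counting the costs in $S$. Let $C_2(\omega')\le\infty$ be the least cost of an $o$–$z$ path avoiding $S$. The functions
$$\tau=C_1-C_2,\qquad \Psi(t)=\mathbb Q(\tau\le t)$$
are determined by $\mathcal H$. They do not involve $U$. We claim that
$$\Psi(\tau(\Omega))\le M_1+\beta. \tag{3}$$

Let $A=\sum_{v\in S}\omega_v$. Optimality of $X$ gives $\tau(\Omega)<-A$. Now keep the costs up to level $b$, and replace $\Omega$ by an $\omega'$ with $\tau(\omega')<-A$. The new optimal path must visit some $u\in S$. Unless $\mathcal B$ occurs in the new environment, this path stays in levels $\le b$ before reaching $u$. It then agrees with $\pi$ up to $u$, because both are the cheapest path to $u$ within those levels. Since $r(u)>a-\ell$, the segment $\pi_{a-\ell}$ is unchanged. This proves (3).

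We have $\mathbb Q(\Psi(\tau)\le t)\le t$ for $t\in[0,1]$. Hence
$$\rho=\frac{M_0}{(M_0+\Psi(\tau))^2}$$
satisfies $\int\rho\,d\mathbb Q\le\int_0^1M_0(M_0+t)^{-2}dt\le1$.

The information $I(U;\Omega\mid\mathcal H)$ is at most the expected relative entropy of the law of $\Omega$ given $(\mathcal H,U)$ with respect to any $\mathcal H$-measurable subprobability measure. Using $\rho\,\mathbb Q$ and (3), we obtain
$$I(U;\Omega\mid\mathcal H)\le\mathbb E\log\frac{(M_0+M_1+\beta)^2}{M_0M}. \tag{4}$$
The event $S=\emptyset$ is harmless: it contributes zero on the left, and the integrand on the right is nonnegative.

Summing over the possible values of $\pi_{a-\ell}$ given $\mathcal F_b$ shows that
$$\mathbb E[M_0/M_1]\le1,\qquad \mathbb E[\beta/M_1]\le n^D\,\mathbb P(\mathcal B)\le1.$$
By Jensen's inequality, $\mathbb E\log(M_0+M_1+\beta)\le\mathbb E\log M_1+\log3$. Substituting in (4) proves the lemma. ∎

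### 2.3 Proof of Theorem 4

Suppose $\mathbb P(|T-Y|\le R)>3\delta$ with $1\le R\le n$. Let $E$ be the intersection of this event, $\mathcal B^c$, and the event in hypothesis 3. For large $n$ we have $\mathbb P(E)\ge\delta$. A tilde denotes a quantity computed under $\mathbb P(\cdot\mid E)$.

For intervals $W=(a,a+\ell]\subset[0,n]$ with $\ell\ge\ell_0$, put
$$g(W)=\tilde{\mathsf h}(T\mid\mathcal G_W).$$
This increases with $W$. Since $Y$ is $\mathcal G_W$-measurable, $g(W)\le\log 2R$.

**The initial scale.** Let $W$ have length $\ell_0$, and let $v\in X_W$. Given $X$ and all other costs, $\omega_v$ has its original law conditioned on a half-line $(-\infty,\theta)$. At points where $F\ge1/D$, this conditional density is at most $D^2$. Also
$$\mathbf 1_E\le\frac D{|X_W|}\sum_{v\in X_W}\mathbf 1\{F(\omega_v)\ge1/D\}.$$
Thus the measure $\mathbb P(T\in\cdot\,,E\mid\mathcal G_W)$ has density at most $D^3$. By Jensen's inequality,
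$$g(W)\ge\tilde{\mathbb E}\log\mathbb P(E\mid\mathcal G_W)-3\log D\ge\log(\delta/D^3). \tag{5}$$

**One scale.** Let $a\ge\ell\ge\ell_0$ and $W=(a,a+3\ell]\subset[0,n]$. Let $W_1,W_2$ be the first and last thirds of $W$. Let $A,B$ be the sums of the costs in $X_{W_1},X_{W_2}$, and put $\mathcal G=\mathcal G_{W_1\cup W_2}$.

Then $T-A-B$ is $\mathcal G$-measurable, and $(A,B)$ has a joint density given $\mathcal G$ and $E$. Conditioning reduces entropy, so
$$\tilde I(T;A\mid\mathcal G)\le g(W)-g(W_2),\qquad \tilde I(T;B\mid\mathcal G)\le g(W)-g(W_1). \tag{6}$$

Use the notation of Lemma 6. On $E$ we have $S=X_{W_1}$, because $\mathcal B$ fails. So on $E$, the vector $U$ determines $A$, and $\mathcal G$ determines $\mathcal H$. Moreover $(\mathcal H,\Omega)$ determines $X$, since $U$ contributes equally to all paths beginning with $\pi$. It therefore determines $(\mathcal G,B)$ on $E$. The chain rule gives
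$$\tilde I(A;B\mid\mathcal G)\le\tilde I(U;\Omega\mid\mathcal H)\le\delta^{-1}I(U;\Omega\mid\mathcal H,\mathbf 1_E)\le\delta^{-1}\big(J(a,\ell)+\log2\big).$$
Apply Lemma 5 conditionally on $\mathcal G$, then Jensen's inequality and (6):
$$2g(W)-g(W_1)-g(W_2)\ge c_0\exp\!\big(-8\delta^{-1}(J(a,\ell)+\log2)\big). \tag{7}$$

**Summing over scales.** Put $\ell_k=3^k\ell_0$ and $k_*=\lfloor\frac1{10}\log_3n\rfloor$. Let $g_k$, $e_k$ and $J_k$ be the averages of $g((a,a+\ell_k])$, $e(a,a+\ell_k)$ and $J(a,\ell_k)$ over $a\in[n/3,2n/3]$.

Both $|g|$ and $e$ are $O(\log n)$. Shifting $a$ by $O(n^{9/10})$ therefore changes their averages by $O(n^{-1/10}\log n)$. Hence, for large $n$,
$$J_k\le e_{k-1}+e_k-2e_{k+1}+3,\qquad 0\le k<k_*.$$
By (2), $\sum_{k<k_*}J_k\le3D\log n+3k_*\le C(D)k_*$.

Average (7) over $a$, sum over $k$, and apply Jensen's inequality again. This gives $g_{k_*}-g_0\ge c_1k_*-o(1)$, with $c_1=c_1(D,\delta)>0$. By (5),
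$$\log2R\ge c_1k_*-C.$$
This is impossible for $R=n^c$ with $c$ small and $n$ large. ∎

## 3. The lattice models

Call a cost *low* if $F(\omega)<\kappa$. For small $\kappa=\kappa(d)$, the probability that some $m$-step path from a given point has more than $m/2$ low costs is at most
$$(2d)^m2^m\kappa^{m/2}\le e^{-m}. \tag{8}$$

**Theorem 2 for (L).** Take costs $-\xi$, let the level be time, and add a sink. There is no backtracking. Hypothesis 3 follows from (8) and a union bound. Apply Theorem 4 with $Y$ constant. ∎

**Theorem 2 for (F).** We use two published estimates, valid under our assumptions. Kesten [K] proved
$$\mathbb P\big(|T(0,y)-\mathbb ET(0,y)|\ge u|y|^{1/2}\big)\le Ce^{-cu}\qquad(0\le u\le c|y|).$$
Alexander [A1] proved $0\le\mathbb ET(0,y)-\mu(y)\le C|y|^{1/2}\log|y|$ for $|y|\ge2$.

Put $N=\mu(x)$ and $\Lambda=\{y:\mu(y)\le2N\}$. For every $p$, both of the following hold with probability $1-O(N^{-p})$.

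- $|T(0,y)-\mu(y)|\le N^{3/4}$ whenever $\mu(y)\le3N$. For $|y|\le\sqrt N$, this follows by using a fixed path.
- Each self-avoiding path in $\Lambda$ with $m\ge\sqrt N$ edges has at least $m/2$ edges that are not low. In particular its passage time is at least $cm$.

On this event the geodesic stays in $\Lambda$. Along it, $\mu$ differs from the elapsed time by at most $N^{3/4}$.

Subdivide each edge of $\Lambda$ by a marked midpoint carrying its weight. We apply Theorem 4 with $N/10$ in place of $n$, and with levels $r=\mu-\theta N$, where $\theta\in\{0.1,0.8\}$. Hypotheses 1 and 2 hold for every sufficiently large fixed $D$.

Consider a window $W$ of length $\ell_0$. The geodesic has a subpath with levels in $W$ and at least $c\ell_0$ edges. So $X_W$ has at least $c\ell_0/2$ costs that are not low. Also $X_W$ lies in a subpath of passage time at most $2\ell_0$, so $|X_W|\le C\ell_0$. This gives hypothesis 3, and Theorem 4 applies. ∎

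**Proof of Theorem 3.** In the same graph, let $Y\le\infty$ be the least cost of a path from $0$ to $x$ avoiding $X_{[0,N/10]}$. It is $\mathcal G_{[0,N/10]}$-measurable. By Theorem 4, $Y-T\to\infty$ in probability.

With probability tending to one, $\gamma'=\gamma(u,x+u)$ also stays in $\Lambda$ and backtracks by $O(N^{3/4})$. Suppose it avoids $X_{[0,N/10]}$. Join its ends to $0$ and $x$ by fixed paths of length $|u|_1$, with total weight $Z$. Then $Y\le T+2Z$. Since $Z$ is tight, this has probability tending to zero.

Using both values of $\theta$, we find that $\gamma'$ meets $\gamma=\gamma(0,x)$ in both regions $\mu/N\in[0.1,0.2]$ and $\mu/N\in[0.8,0.9]$. By uniqueness of geodesics, they coincide between the meeting points. By the backtracking bound, they coincide in the region $\mu/N\in[0.3,0.7]$. This proves (a).

For (b), we average over translations as in [DEP1]. Uniformly in $y\in\mathcal M_x$,
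$$\mathbb P(y\in\gamma)=\mathbb P(y+u\in\gamma')\le\mathbb P(y+u\in\gamma)+o(1).$$
With probability $1-O(R^{-d})$, the box $y+[-R,R]^d$ has $T$-diameter at most $CR$, and every self-avoiding path starting in it with $m\ge R$ edges costs at least $cm$. On this event $\gamma$ visits the box at most $CR$ times. Summing over $u\in[-R,R]^d$ gives
$$\limsup_{|x|\to\infty}\max_{y\in\mathcal M_x}\mathbb P(y\in\gamma)\le CR^{1-d}.$$
Let $R\to\infty$. ∎

## 4. The fluctuation scale of the Poisson model

### 4.1 Preliminaries

Each $\xi_k$ is bounded and upper semicontinuous. Hence maximizers exist, and $T_{i,j}(x,y)-\xi_j(y)$ is continuous in $(x,y)$. The suprema and selections of endpoints below can be made over rational points and Poisson points, so they are measurable.

Put
$$G_{i,j}(x,y)=T_{i,j}(x,y)+\frac{|x-y|^2}{2(j-i)}\in[0,j-i].$$
The shears $(k,x)\mapsto(k,x+a+kq)$, with $a,q\in\mathbb R^d$, preserve the law of the environment and carry minimizers to minimizers. They preserve $G$ at corresponding endpoints.

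Let $Z_n=\max_yT_{0,n}(0,y)$. Continuing from a maximizing endpoint gives $Z_{n+m}\ge Z_n+Z_m'$, where $Z'_m$ is an independent copy of $Z_m$. Therefore, for $\theta\geq0$, the limits
$$\lambda=\lim_n\frac{\mathbb EZ_n}n\in(0,1],\qquad \Gamma(\theta)=\lim_n\frac1n\log\mathbb Ee^{\theta(Z_n-\lambda n)}$$
exist and equal the corresponding suprema. The function $\Gamma$ is convex. Changing one time layer changes $Z_n$ by at most $1$, so the Jensen and bounded differences inequalities give $0\le\Gamma(\theta)\le\theta^2/8$.

Define the fluctuation scale
$$s_n=\min\{s\ge1:\ n\Gamma(1/s)\le1\}.$$
It is nondecreasing, and $s_n\le\sqrt n$. If $s_n>1$, then $n\Gamma(1/s_n)=1$.

Write $Q(w)=[-w,w]^d$, and set
$$L_{i,j}=G_{i,j}-\lambda(j-i),\qquad L_n=L_{0,n}(0,0),\qquad \nu_m=\max_{k\le m}\mathbb EL_k^-,$$
$$S_n(w)=\sup_{x,y\in Q(w)}L_{0,n}(x,y),\qquad Y_n(w)=\sup_{1\le k\le n,\ x\in Q(w),\ y\in\mathbb R^d}\big(T_{0,k}(x,y)-\lambda k\big).$$
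Note that $S_n(w)\le Y_n(w)+2dw^2/n$.

**Lemma 7.** If $1\le m\le n$, $b\ge\nu_m$ and $b,u,w>0$, then
$$\mathbb P(Y_n(w)>ub)\le C\,\frac nm\Big(1+\frac w{\sqrt{mb}}\Big)^de^{3n\Gamma(1/b)-u}.$$

*Proof.* On the event, let $k$ be the first time the level $ub$ is exceeded. Choose witnesses $x,y$ using only layers $1,\dots,k$. Let $x'$ be a nearest point to $x$ in $\sqrt{mb}\,\mathbb Z^d$, and let $k'$ be the least multiple of $m$ with $k'\ge k$.

Given these choices and those layers, $L_{-m,0}(x',x)$ and $L_{k,k'}(y,y)$ are independent. The second is $0$ if $k'=k$. By Markov's inequality, each is at least $-2b$ with probability at least $1/2$. If both are, then
$$\max_{y'}T_{-m,k'}(x',y')-\lambda(k'+m)\ge(u-C)b.$$
For fixed $(x',k')$ this has probability at most $e^{3n\Gamma(1/b)-u+C}$, since $k'+m\le3n$. Sum over $(x',k')$. ∎

In particular, if $C_1=C_1(d)\geq2$ is large and $a=C_1(s_n+\nu_m)\log(2n/m)$, then
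$$\mathbb P\big(Y_n(\sqrt{na})>ua\big)\le Ce^{-3u},\qquad u\ge0. \tag{9}$$

**Lemma 8.** For all $n\ge1$ and $a>0$, we have $\mathbb E\exp\big(S_n(\sqrt{na})/a\big)\ge c\,e^{n\Gamma(1/a)}$.

*Proof.* Put $w=\sqrt{na}$, and cover $\mathbb R^d$ by the cubes $w\zeta+Q(w)$, $\zeta\in\mathbb Z^d$. In a slab of duration $n$, all paths from cube $\zeta$ to cube $\zeta'$ satisfy
$$\mathcal R-\lambda n\le S-a\big(|\zeta-\zeta'|^2/4-2d\big),$$
where $S$ depends only on that slab and has the law of $S_n(w)$. Sum over the sequences of cubes visited at times $n,2n,\dots,jn$. Independence of the slabs gives
$$\mathbb Ee^{(Z_{jn}-\lambda jn)/a}\le\big(C\,\mathbb Ee^{S_n(w)/a}\big)^j.$$
Let $j\to\infty$. ∎

### 4.2 Uniform bounds

For $\alpha\in(0,1/2]$, put $\bar s_n=\max_{k\le n}s_k(n/k)^\alpha$. Then $\bar s_n\le\sqrt n$, and $\bar s_k\le(k/n)^\alpha\bar s_n$ for $k\le n$.

**Lemma 9.** For every $p\ge1$,
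$$\Big\|\sup_{x,y\in Q(\sqrt{n\bar s_n})}|L_{0,n}(x,y)|\Big\|_p\le C_{p,\alpha}\,\bar s_n .$$

*Proof.* **Step 1: a good path in a corridor.** Let $1\le m,m'\le n/4$. Put
$$k=n-2m,\qquad a=C_1(s_n+\nu_{m'})\log(2n/m'),\qquad w=\sqrt{ka}.$$
Lemma 8 gives $\mathbb Ee^{S_k(w)/a}\ge c$, and (9) gives $\mathbb Ee^{2S_k(w)/a}\le C$. By the Paley–Zygmund inequality, with probability at least $2c_2$ there is a path on $[0,k]$ with both ends in $Q(w)$ and reward at least $\lambda k-C_2a$. These constants depend only on $d$.

Suppose such a path has $e\cdot\gamma_j>Rw$ at some time $j$, for a signed coordinate vector $e$. Put $q=we/k$. Shearing by $-q$ gives
$$\mathcal R(\gamma_{[0,j]})-\lambda j\le Y'-q\cdot(\gamma_j-\gamma_0)+j|q|^2/2\le Y'-(R-2)a,$$
where $Y'$ is a copy of $Y_k(w)$. Time reversal gives $\mathcal R(\gamma_{[j,k]})-\lambda(k-j)\le Y''+1$ for another copy $Y''$. Hence $Y'+Y''\ge(R-C)a$.

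For a large constant $R$, (9) bounds the probability of this by $c_2$, even after summing over $e$. So with probability at least $c_2$, a path of reward at least $\lambda k-C_2a$ exists inside $Q(Rw)$. That event depends only on the environment in the corridor.

**Step 2: the lower tail.** Place disjoint corridors in the time interval $[m,n-m]$, centred at $3Rwje_1$ for $j\ge1$. The index $J$ of the first corridor containing such a path has a geometric tail. The endpoints $x,y$ of the path can be chosen independently of the layers outside $(m,n-m]$. Concatenation gives
$$L_n\ge L_{0,m}(0,x)+L_{n-m,n}(y,0)-CJ^2(n/m)a.$$
By shear invariance,
$$\|L_n^-\|_p\le2\|L_m^-\|_p+C_p\frac nm(s_n+\nu_{m'})\log\frac{2n}{m'}. \tag{10}$$

Choose $\varepsilon$ with $2\varepsilon^\alpha\le1/3$. Then choose $\varepsilon'\le\varepsilon$ with $2C_p\varepsilon^{-1}(\varepsilon')^\alpha\log(4/\varepsilon')\le1/3$. Take $m=\lfloor\varepsilon n\rfloor$ and $m'=\lfloor\varepsilon'n\rfloor$. If $\|L_j^-\|_p\le K\bar s_j$ for all $j<n$, and $n$ is large, then (10) gives $\|L_n^-\|_p\le(2K/3+C)\bar s_n$. For large $K$, induction yields
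$$\|L_n^-\|_p\le K\bar s_n\quad\text{for all }n. \tag{11}$$

**Step 3: uniformity.** Now let $w=\sqrt{n\bar s_n}$. Lemma 7, with $m=n$ and $b=C\bar s_n$, bounds the positive part of the supremum.

For the negative part, assume $n\ge8$. Put $i_*=\lfloor\log_2n\rfloor-2$ and $t_i=2^{i_*-i}$. Let $x_i,y_i$ be nearest points to $x,y$ in $2^{-i}w\mathbb Z^d$. Concatenate optimal paths through
$$(0,x),\ (t_{i_*},x_{i_*}),\dots,(t_0,x_0),\ (n-t_0,y_0),\dots,(n-t_{i_*},y_{i_*}),\ (n,y).$$
The first and last steps lose at most a constant. At level $i$ there are at most $C2^{id}$ possible pieces. Each has duration comparable to $2^{-i}n$, and its chord has kinetic energy at most $C2^{-i}\bar s_n$. By (11), the norm of the negative part is at most
$$C\bar s_n\sum_{i\ge0}\big(2^{id/p-i\alpha}+2^{-i}\big).$$
The sum converges for $p>d/\alpha$, which suffices. ∎

### 4.3 Proof of Theorem 2 for (P)

The optimal path for $T_{0,n}(0,0)$ has kinetic energy at most $n$, so it stays in $Q(2n)$. It is linear between the Poisson points it visits.

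Condition on the positions of the points. Form an acyclic graph from $(0,0)$, $(n,0)$ and the Poisson points in $[1,n-1]\times Q(2n)$. The edge from $(i,x)$ to $(j,y)$, $i<j$, costs $|x-y|^2/(2(j-i))$. Vertex costs are minus the marks, and the level is time. With probability tending to one there are at most $n^{d+2}$ vertices. There is no backtracking.

It remains to check hypothesis 3. Let $(i,j]$ contain the integer times of a window, and put $\ell=j-i\asymp n^{4/5}$. By Lemma 9 and a union bound, with probability tending to one, $G_{i,j}\ge\lambda\ell/2$ on $Q(2n)^2$ for all such windows. For the optimal path $\gamma$, with mean velocity $q$ on the window,
$$G_{i,j}(\gamma_i,\gamma_j)=\sum_{k=i+1}^j\Big(\xi_k(\gamma_k)-\tfrac12|\gamma_k-\gamma_{k-1}-q|^2\Big).$$
So $\gamma$ visits between $\lambda\ell/2$ and $\ell$ points in the window. Its kinetic energy relative to a nearest integer vector $q'$ to $q$ is at most $C\ell$.

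Points with low cost form Poisson processes of intensity $\kappa$. Consider chains $(k_l,x_l)$ of at least $\lambda\ell/4$ low points in the window, starting in $Q(2n)$, with
$$\sum_l\frac{|x_{l+1}-x_l-(k_{l+1}-k_l)q'|^2}{2(k_{l+1}-k_l)}\le C\ell.$$
Bound the indicator of this constraint by $\exp(C\ell-\text{left side})$, and compute the Gaussian integrals. Summing over times, windows and $q'$ bounds the expected number of chains by $n^CC^\ell\kappa^{\lambda\ell/4}$. This tends to zero for small $\kappa$.

Thus the event in hypothesis 3 has probability tending to one, for large $D$. Its conditional probability given the positions tends to one in probability. Theorem 4 applies. ∎

## 5. Bottlenecks

### 5.1 Good scales

Theorem 2 gives $\mathbb E|L_n|\ge n^{c_*}$ for some $c_*\in(0,1/2]$ and all large $n$. Fix $\alpha=c_*/3$. By Lemma 9, $n^{c_*}\le C\bar s_n\le Cn^\alpha s_n$. Hence
$$s_n/n^\alpha\to\infty.$$

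Call $n$ *good* if
$$s_k\le s_n\max\{(k/n)^\alpha,(k/n)^{2/3}\}\quad\text{for all }k\ge1.$$
The scale $n=1$ is good. There are also arbitrarily large good scales. Indeed, take a large $N$ that maximizes $s_k/k^\alpha$ over $k\le N$. Then any $n\ge N$ that maximizes $s_k/k^{2/3}$ over $k\ge N$ is good. At a good scale, $\bar s_{tn}\le t^{2/3}s_n$ for integers $t\ge1$.

Fix a good $n$ and write $s=s_n$. **In the rest of this section, time is measured in units of $n$ and space in units of $\sqrt{ns}$.** Constants do not depend on $n$. For integers $i<j$, put
$$\mathcal L_{i,j}(x,y)=s^{-1}L_{in,jn}(x\sqrt{ns},y\sqrt{ns}),\qquad \mathcal T_{i,j}(x,y)=\mathcal L_{i,j}(x,y)-\frac{|x-y|^2}{2(j-i)},$$
$$K_i=1\vee\sup_{0\le j<k,\ x,y}\frac{|\mathcal L_{i+j,i+k}(x,y)|}{(k+|x|+|y|)^{3/4}}.$$
The variable $K_i$ depends only on the environment after time $i$. Moreover,
$$\|K_i\|_p\le C_p\quad\text{for every }p. \tag{12}$$
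To see this, cover the range $k+|x|+|y|\le t$ by $Ct^{2d+2}$ choices of times and unit cubes. By Lemma 9 and shear invariance, the supremum of $|\mathcal L|$ for each choice has $p$-norm at most $C_pt^{2/3}$. Finally, $t^{(2d+2)/p+2/3-3/4}$ is summable over dyadic $t$ when $p$ is large.

**Lemma 10.** Let $\gamma$ be a minimizer on $[0,N]$, where $N\le\infty$. Put $v_j=(\gamma_j-\gamma_0)/j$. If $N=\infty$, assume that $v_\infty=\lim v_j$ exists. If $|v_N|\le1$ and $K_0\le K$, then for integers $1\le t\le N$,
$$|\gamma_t-\gamma_0-tv_N|\le C(K)\,t^{1/2}(t+|\gamma_0|)^{3/8}.$$

*Proof.* Rewards add along a minimizer. So for $0<i<j$,
$$\frac{ij}{2(j-i)}|v_i-v_j|^2=\mathcal L_{0,i}(\gamma_0,\gamma_i)+\mathcal L_{i,j}(\gamma_i,\gamma_j)-\mathcal L_{0,j}(\gamma_0,\gamma_j).$$
Let $V=\sup_{j\ge t}|v_j|<\infty$ and $\eta=1+|\gamma_0|/t$. For $t\le i<j\le2i$ we obtain
$$|v_i-v_j|\le C\sqrt K\,i^{-1/8}(\eta+V)^{3/8}.$$
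Dyadic summation extends this to all $j>i$, including $j=N$. Thus $V\le1+C\sqrt K(\eta+V)^{3/8}$, and so $V\le C(K)\eta$. Now take $i=t$ and $j=N$. ∎

For an integer $t\ge1$, put
$$\mathcal S_t=\sup_{x,y\in Q(t^{7/8})}\mathcal L_{t,2t}(x,y),\qquad \psi(u)=\mathbb P(\mathcal S_t>ut^{3/4}).$$
By (12), $\psi(u)\le C_pu^{-p}$, uniformly in $t$ and $n$.

**Lemma 11.** For all large good $n$ and all $t\ge C$, we have $\psi(t^{1/4}/2)\ge e^{-Ct}$.

*Proof.* Let $S=S_{tn}(\sqrt{tns})/s$. It is stochastically dominated by $\mathcal S_t$. For large $n$ we have $n\Gamma(1/s)=1$, so Lemma 8 gives $\mathbb Ee^S\ge ce^t$.

Take $m=\lfloor\varepsilon n\rfloor$ with $\varepsilon$ a small constant. Goodness and (11) give $s_m,\nu_m\le s/3$. In particular $\Gamma(3/s)\le1/m$. Lemma 7, with duration $tn$ and $b=s/3$, gives $\mathbb Ee^{2S}\le e^{Ct}$. The Paley–Zygmund inequality yields $\mathbb P(S\ge t-C)\ge e^{-Ct}$. ∎

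### 5.2 Forcing all minimizers to meet

**Proposition 12.** There are $t$ and $c>0$ such that the following has probability at least $c$ for all large good $n$: any two one-sided minimizers of slope $0$, started in $Q(1)$ at time $0$, share a Poisson point during $(t,2t]$.

*Proof.* Until the last step, constants do not depend on $t$. Let $\mathcal O$ be the event that $K_{2t}\le K$ and
$$|\mathcal L_{0,t}(x,y)|\le K(t+|x|+|y|)^{3/4}\quad\text{for all }x,y.$$
By (12), $\mathbb P(\mathcal O)\ge1/2$ for a large constant $K$. This event is independent of the slab $(t,2t]$.

**Step 1: minimizers are nearly best in the slab.** Assume $\mathcal O$, and let $\gamma$ be one of the minimizers in question. Put $x=\gamma_t$, $y=\gamma_{2t}$ and $z=\gamma_{10t}$. Lemma 10, started at time $2t$, gives $|z-y|\le Ct^{1/2}(t+|y|)^{3/8}$. Hence, for $y'\in Q(t^{7/8})$,
$$\frac{|z-y'|^2}{16t}\le\frac{|y|^2}{15t}+C(t+|y|)^{3/4}.$$
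Routing through the best pair $x',y'\in Q(t^{7/8})$ at times $t,2t$ shows that
$$\mathcal T_{0,10t}(\gamma_0,z)\ge\mathcal S_t-\frac{|y|^2}{15t}-C(t+|y|)^{3/4}.$$
Following $\gamma$ shows that
$$\mathcal T_{0,10t}(\gamma_0,z)\le\mathcal L_{t,2t}(x,y)-\frac{|x-\gamma_0|^2+|y-x|^2}{2t}+C(t+|x|+|y|)^{3/4}.$$
Use $|x|^2+|y-x|^2\ge\frac38(|x|^2+|y|^2)$, and absorb the lower-order terms by Young's inequality. We obtain
$$\mathcal L_{t,2t}(x,y)-\frac{|x|^2+|y|^2}{10t}>\mathcal S_t-C_3t^{3/4}. \tag{13}$$

**Step 2: two disjoint good paths are rare.** Consider any path crossing the slab, with rescaled endpoints $x,y$ and original reward $\mathcal R$. Define its *score* to be
$$t^{-3/4}\Big(\frac{\mathcal R-\lambda tn}s+\frac{|x-y|^2}{2t}-\frac{|x|^2+|y|^2}{10t}\Big).$$
Let $\mathcal A_u$ be the event that some path has score greater than $u$. Cover the pairs $(x,y)$ by translates of $Q(t^{7/8})^2$. For $u\ge1$, shear invariance gives
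$$\mathbb P(\mathcal A_u)\le\sum_{\zeta\in\mathbb Z^{2d}}\psi\big(u+(|\zeta|^2/20-d)_+\big)\le C\psi(u)^{3/4}.$$
The last step uses $\psi(u+\theta)\le\psi(u)^{3/4}\psi(1+\theta)^{1/4}$ and the decay of $\psi$.

Let $\mathcal D_u$ be the event that two paths with score greater than $u$ share no Poisson point in the slab. The event $\mathcal A_u$ is increasing, and is witnessed by the finitely many points on a path. The van den Berg–Kesten inequality for marked Poisson processes [vdB] bounds the probability that two increasing events occur with disjoint witnesses by the product of their probabilities. Apply it in bounded regions and pass to the limit. For some $C_4\geq1$,
$$\mathbb P(\mathcal D_u)\le\mathbb P(\mathcal A_u)^2\le C_4\psi(u)^{3/2}. \tag{14}$$

**Step 3: choosing the level.** Fix $u_0\ge1$ with $(2C_4)^2\psi(u_0)\le e^{-1}$ for all $t,n$. Put $u_j=u_0+jC_3$. Suppose that
$$\psi(u_{j+1})\le2C_4\psi(u_j)^{3/2}\quad\text{whenever }u_{j+1}\le t^{1/4}/2.$$
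Then $p_j=(2C_4)^2\psi(u_j)$ satisfies $p_{j+1}\le p_j^{3/2}$. For large $t$ this gives
$$\psi(t^{1/4}/2)\le\exp\big(-(3/2)^{ct^{1/4}}\big),$$
which contradicts Lemma 11 once $t$ is a sufficiently large constant. Fix such a $t$.

There is therefore a level $u\geq1$, possibly depending on $n$, with $\psi(u+C_3)\ge e^{-Ct}$ and $\psi(u+C_3)>2C_4\psi(u)^{3/2}$. By (14) and independence, the event
$$\mathcal O\cap\{\mathcal S_t>(u+C_3)t^{3/4}\}\cap\mathcal D_u^c$$
has probability at least $e^{-Ct}/4$. On it, (13) shows that every minimizer in question has score greater than $u$. Any two of them therefore share a Poisson point. ∎

## 6. Proof of Theorem 1

By shear invariance we may take $v=0$. We return to the original units, and use (12) and Lemma 10 with $n=1$.

**Coalescence and uniqueness.** Let $\mathcal C$ be the event that any two slope-zero minimizers started at time $0$ share infinitely many Poisson points. Its complement is analytic, so it is measurable in the completed probability space.

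The event $\mathcal C$ contains the limit superior, over good $n$, of the events in Proposition 12. So $\mathbb P(\mathcal C)>0$. It is invariant under spatial translations, which act ergodically. Hence $\mathbb P(\mathcal C)=1$. The same holds for every starting time.

A finite minimizer is determined by its endpoints and the Poisson points it visits. Since the marks have a density, a.s. the minimizer between any two Poisson points is unique. So is the minimizer from a given deterministic point to any Poisson point. This proves coalescence, and uniqueness from a deterministic point.

**Existence.** Let $\gamma^N$ be minimizers on $[i,N]$ with $\gamma_i^N\to x$ and $\gamma_N^N/N\to0$. By Lemma 10, a subsequence converges pointwise to a path $\gamma$ of slope zero.

For each $k>i$, the function $T_{i,k}(x,y)-\xi_k(y)$ is continuous, while $\limsup_N\xi_j(\gamma_j^N)\le\xi_j(\gamma_j)$ for every $j$. It follows that $\gamma$ is a minimizer, and that $\xi_j(\gamma_j^N)\to\xi_j(\gamma_j)$ for all $j>i$. In particular,
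$$\mathcal R(\gamma^N_{[i,k]})\to\mathcal R(\gamma_{[i,k]})\quad\text{for each }k. \tag{15}$$
Taking $\gamma_i^N=x$ and $\gamma_N^N=0$ completes the proof of (a).

**The global solution.** Take any slope-zero minimizer $\gamma^*$, and define
$$h_i(x)=\lim_{k\to\infty}\big[T_{i,k}(x,\gamma_k^*)-T_{0,k}(0,\gamma_k^*)\big].$$
By coalescence, the expression is eventually constant, and the limit does not depend on $\gamma^*$. Concatenation gives $h_i(x)\ge T_{i,j}(x,y)+h_j(y)$. Equality holds along a slope-zero minimizer from $(i,x)$. Thus (1) holds. The increments $h_i-h_i(0)$ are a fixed function of the layers after time $i$, so they are stationary.

For $|x|\ge1$, put $t=\lceil|x|^{8/7}\rceil$. By Lemma 10, the slope-zero minimizers from $(i,x)$ and $(i,0)$ are within $Ct^{7/8}$ of the origin at time $i+t$. Here $C$ depends on $K_i$. For every $y$ in that range,
$$|T_{i,i+t}(x,y)-T_{i,i+t}(0,y)|\le Ct^{3/4}.$$
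By (1), $|h_i(x)-h_i(0)|\le C|x|^{6/7}$.

**Attraction.** Let $x_N\to x$. Let $\gamma^N$ and $\hat\gamma^N$ be optimal paths for $h_i^N(x_N)$ and $h_i^N(0)$. The bound $0\le G_{i,N}\le N-i$ and the assumption on $\varphi_N$ show that their endpoints are $O(N)$. On that range, both $L_{i,N}$ and $\varphi_N$ are $o(N)$. The quadratic cost then forces the endpoints to be $o(N)$.

From any subsequence, extract a further one along which both paths converge to slope-zero minimizers $\gamma,\hat\gamma$. These agree from some time $k$ on. Exchanging the parts of $\gamma^N$ and $\hat\gamma^N$ after time $k$ changes the kinetic energy of the connecting steps by $o(1)$. Optimality of both paths and (15) give
$$h_i^N(x_N)-h_i^N(0)\to\mathcal R(\gamma_{[i,k]})-\mathcal R(\hat\gamma_{[i,k]})=h_i(x)-h_i(0).$$
Since $x_N\to x$ was arbitrary, the convergence is locally uniform and $h_i$ is continuous. This proves (b) and (c).

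**Uniqueness of the stationary solution.** Let $f$ be a random global solution with $f_i-f_i(0)$ stationary and $f_i(x)=o(|x|)$. Put $\varphi_N=f_N-f_N(0)$. Then $\sup_y|\varphi_N(y)|/(N+|y|)\to0$ in probability, and hence a.s. along a subsequence. Part (c) gives $f_i-f_i(0)=h_i-h_i(0)$ for all $i$. By (1), the constant $f_i-h_i$ does not depend on $i$. ∎
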